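# Chaotic Levels of Quasiperiodic Functions on the Plane and the Dimension of the Exceptional Set

Claude

*Autonomous unpublished manuscript*

**Abstract:** *We study the directions of 2-planes for which a fixed level of a periodic function of $m$ variables has open lines, none of which lies in a strip. For every $m\ge4$ we find an open set of functions and levels for which these directions have Hausdorff codimension at most $2/(m-1)$ in the Grassmannian. For four periods the bound is $2/3$. This proves, on an open set of functions and levels, Novikov's 1999 conjecture that the exceptional set has codimension less than one. The codimension tends to zero as the number of periods grows.*

Let $f$ be a $C^2$ function on the torus $T^m=\mathbb R^m/\mathbb Z^m$. A **direction** $\Pi$ is a point of the Grassmannian of 2-planes in $\mathbb R^m$, which has dimension $2(m-2)$. The restrictions of $f$ to the planes parallel to $\Pi$ are quasiperiodic functions with $m$ periods.

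Fix a level $c$. An **open line** is an unbounded connected component of $\{f=c\}$ in one of these planes. As in [5], unbounded complexes of separatrices are included. We call $\Pi$ **chaotic** for $(f,c)$ if open lines exist and no unbounded connected part of an open line lies in a strip of finite width.

**Problem:** How large is the set of chaotic directions?

For $m=3$ this question comes from the conductivity of metals in a strong magnetic field. Zorich and Dynnikov showed that open lines typically lie in strips [2, 3]. It was conjectured in [4] that the chaotic directions of a generic level have dimension less than one on the sphere, that is, codimension greater than one. Larger sets occur for special symmetric surfaces. For the surface of [6] one obtains the Rauzy gasket, whose dimension lies strictly between 1 and 2 [7, 8].

The case $m=4$ was opened by Novikov [1]. A complete proof that regular behaviour is open and dense was given by Dynnikov and Novikov [4]. In Remark 2 of [1], Novikov conjectured that the exceptional directions have measure zero, but that in the generic case their Hausdorff codimension is *less* than one. Chaotic examples are known for potentials with rotational symmetry [9], and the subject is surveyed in [5]. We know of no earlier dimension estimate of the conjectured kind.

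**Theorem 1.** *For every $m\ge4$ there is a nonempty open set $\mathcal U\subset C^2(T^m)\times\mathbb R$ such that, for every $(f,c)\in\mathcal U$, the set of chaotic directions has Hausdorff dimension at least*
$$2(m-2)-\frac{2}{m-1}.$$
*For four periods the dimension is at least $10/3$ in the 4-dimensional Grassmannian.*

Being open, $\mathcal U$ contains trigonometric polynomials, Morse functions and regular levels. Thus the analogue of the three-period conjecture fails for every $m\geq4$.

A direction also defines a constant Poisson bracket of rank 2 on $T^m$, and the level lines are the trajectories of the Hamiltonian $f$. In the integrable case of [1, 4] they follow one integral hyperplane. Our directions have an infinite sequence of such hyperplanes, each valid up to a finite scale. The result is described by the next theorem, from which Theorem 1 is deduced. The *width* of a plane set is the least width of a strip containing it.

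**Theorem 2.** *For $(f,c)\in\mathcal U$, the directions $\Pi$ with the following two properties form a set of Hausdorff dimension at least $2(m-2)-2/(m-1)$.*

*(i) Any two independent integer covectors have independent restrictions to $\Pi$.*

*(ii) In planes parallel to $\Pi$, each of the sets $\{f>c\}$ and $\{f<c\}$ contains paths of arbitrarily large width.*

The proof is a renormalization. Suppose the regions $f>c$ and $f<c$ form alternating bands which are on the verge of breaking. After a small change of direction, a band is cut whenever the plane passes through a translate of a small simplex. Near a suitable resonance the cuts line up and form new bands. A new band breaks at a hole in a lattice covering by the old simplices, and this hole is again a simplex. So the construction can be repeated, and we count the ways of doing so.

The accumulation of new stability zones at the boundary of old ones is known for three periods [3]. Holes in coverings by simplices, and their study by means of horospheres, come from the Frobenius problem [10, 11].

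Put $d=m-2\ge2$. Step 1 fixes some data depending only on $d$. We then choose positive constants
$$\delta_2\gg\varepsilon\gg\gamma\gg\rho\gg\kappa\gg\delta\gg r\gg\eta,$$
each sufficiently small in terms of the preceding ones. The symbols $C$, $O(\cdot)$ depend only on Step 1. The symbols $C_*$, $O_*(\cdot)$ may also depend on $\delta_2,\dots,\kappa$, and $C_r$ may also depend on $\delta,r$. None of them depends on $\eta$ or on the stage of the construction. Brackets $\langle\cdot\rangle$ denote the mean over $i=0,\dots,d$.

**1. Coverings by simplices.** A *simplex* is a family of covectors $\nu_0,\dots,\nu_d$ on $\mathbb R^d$ which span the dual space and have sum zero.

Let $G_i$ be $C^1$ functions on $\mathbb R^d$ with $dG_i$ uniformly close to $\nu_i$. There is exactly one point $\theta_0$, the *centre*, where all $G_i$ take a common value $h$, the *height*. Moreover,
$$\max_i G_i\ge h+|\theta-\theta_0|/C,\qquad \min_i G_i\le h-|\theta-\theta_0|/C .$$

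**Lemma 1.** *There are a simplex $\nu$, distinct non-collinear vectors $u_0,\dots,u_d\in\mathbb Z^d$ with $\langle\nu_i(u_i)\rangle<0$, and $\delta_0>0$ with the following property. Suppose $|dG_i-\nu_i|\le\delta_0$, and let $E$ be a matrix with $|E/\ell-I|\le\delta_0$ for some $\ell>0$.*

*(a) If the functions $G_i'(\theta)=G_i(\theta+Eu_i)$ have height within $\delta_0\ell$ of $c$, then the complement of $\{\min G_i>c\}+E\mathbb Z^d$ is $\{\max G'_i\le c\}+E\mathbb Z^d$.*

*(b) If the functions $G_i'(\theta)=G_i(\theta-Eu_i)$ have height within $\delta_0\ell$ of $c$, then the complement of $\{\max G_i<c\}+E\mathbb Z^d$ is $\{\min G'_i\ge c\}+E\mathbb Z^d$.*

*Both statements also hold with strict and non-strict inequalities interchanged.*

*Proof.* Choose $\nu$ so that the $d^2$ entries of $\nu_1,\dots,\nu_d$ are linearly independent over $\mathbb Q$. The periodic function
$$M(\theta)=\max_{u\in\mathbb Z^d}\min_i\nu_i(\theta+u)$$
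has a minimum $-\mu<0$ at some point $\theta_*$. Call a pair $(u,i)$ active if $\nu_i(\theta_*+u)=\min_j\nu_j(\theta_*+u)=-\mu$. Each $\nu_i$ is injective on $\mathbb Z^d$, so each index occurs in at most one active pair.

Choose one active pair for every $u$ that occurs. If an index were missing from the chosen pairs, we could decrease the other $d$ forms simultaneously and so decrease $M$. Hence the active pairs are $(u_i,i)$, with $d+1$ distinct vectors $u_i$, and $\mu=-\langle\nu_i(u_i)\rangle$.

By rational independence, $\mu$ determines the $u_i$ up to a common translation. Thus $\theta_*$ is unique modulo $\mathbb Z^d$. Also $\nu_i(u_i)<\nu_i(u_j)$ for $j\ne i$. So all $u_i$ are vertices of their convex hull, and they are not collinear.

On a small ball $W$ about $\theta_*$ we have $M=\max_i\nu_i(\theta+u_i)$, and all the comparisons giving this formula are strict. Both $M$ outside $W+\mathbb Z^d$ and $\max_i\nu_i(\theta+u_i)$ outside $W$ exceed $-\mu$ by a fixed amount.

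Now normalize the $G_i$ to have centre $0$ and height $0$, with $\ell=1$. Only finitely many $u$ matter on a fundamental domain. Hence the facts just listed persist for $\max_u\min_iG_i(\theta+Eu)$ when $\delta_0$ is small. Since $c=-\mu+O(\delta_0)$, this proves (a). Applying (a) to $-G_i(-\theta)$ gives (b). ∎

Put $\nu^1=\nu$, and let $\nu^2$ be a simplex within $\delta_0/2$ of it. Put $\mu^\tau=-\langle\nu^\tau_i(u_i)\rangle>0$ for $\tau=1,2$. For a covector $e$, let $T(e)$ be the $2\times d$ matrix with rows
$$\langle e(u_i)\nu^1_i\rangle,\qquad-\langle e(u_i)\nu^2_i\rangle .$$
The first row is a linear function of $e$ of rank at least 2, because the $u_i$ are not collinear. When it is nonzero, the second row can be perturbed freely by varying $\nu^2$. So we can fix $\nu^2$, four closed balls of covectors $U_1,\dots,U_4$, and $0<\delta_1<\delta_0$, such that the sets
$$S_j=\{T(e\hat E): e\in U_j,\ |\hat E-I|\le\delta_1\}$$
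consist of matrices of rank 2 and no line through the origin meets two of them.

Let $S$ be a closed $\omega$-neighbourhood of $\bigcup_j\pm S_j$ which still consists of matrices of rank 2. Put $R=\max_S|\cdot|$ and $t_0=\omega/(2R)$.

**2. States.** Write points of $\mathbb R^m$ as $(y,p)\in\mathbb R^2\times\mathbb R^d$, and put $\Lambda=\mathbb Z^m$. We use the chart of directions $\{p=Ay\}$. Put
$$z(y,p)=p-Ay,\qquad \Pi_\theta=\{z=\theta\}.$$
A covector $N$ splits as $N(y,p)=N_A(y)+N^\perp(z)$, where $N^\perp$ does not depend on $A$.

A *frame* is a basis $(K,L,\zeta_1,\dots,\zeta_d)$ of the integer covectors. Put $k=K_A$ and $l=L_A$. Where $k,l$ are independent, the planes have equations $\zeta=\vartheta+aK+bL$, and $(a,b)\in\mathbb R^{2d}$ are coordinates in place of $A$. We have
$$z=E(\zeta-aK-bL),\qquad\theta=E\vartheta,$$
where the columns of $E$ are the $z$-values of the basis of $\Lambda\cap\ker K\cap\ker L$ dual to $\zeta$. Describing a variation of the plane at its point $X=(y,\theta+Ay)$ in both ways gives
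$$d\theta+dA\,y=E\big(d\vartheta+K(X)\,da+L(X)\,db\big),\qquad dA=E(da\,k+db\,l).\tag1$$

In Step 3 we shall attach to $f$ certain $C^1$ functions $g_i^\tau(\cdot,A)$ on $\mathbb R^d$. Their differentials are within $\delta$ of $\nu_i^\tau$, and $|\partial g_i^\tau/\partial A|\le\delta$. A *gate of type $\tau$* is a family
$$G_i(\theta)=g^\tau_i(\theta+Ay_i-p_i,\,A),\qquad i=0,\dots,d,$$
with fixed $y_i\in\mathbb R^2$ and $p_i\in\mathbb Z^d$. To *translate* $G_i$ by $v\in\Lambda$ is to add $v$ to $(y_i,p_i)$. This replaces $G_i(\theta)$ by $G_i(\theta-z(v))$.

Consider a frame and two gates $G^+,G^-$ of different types. Their centres are $\theta_\pm=E\vartheta_\pm$. Their heights are $h_\pm$, written $h^1,h^2$ when ordered by type. Define
$$B_+=\{\max G^+_i\le c\},\qquad B_-=\{\min G^-_i\ge c\},$$
and define $B_\pm^\circ$ by the strict inequalities. We also use the following quantities, all depending on $A$.

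- $X_\pm$ is the point of $\Pi_{\theta_\pm}$ over $y_0^\pm$, and $\lambda=L(X_--X_+)$.
- $\alpha,\beta$ are the $2\times d$ matrices whose $\tau$-th rows are $\langle k(y_i)\nu^\tau_i\rangle$ and $\langle l(y_i)\nu^\tau_i\rangle$, taken over the gate of type $\tau$.
- $\Delta_k,\Delta_l$ are the largest differences of the $k(y_i)$, respectively the $l(y_i)$, within one gate. Put $\Delta=\Delta_k+\Delta_l$.
- $\xi$ is the number for which $k+\xi l$ is proportional to the first coordinate $y^1$.

A **state** consists of a frame, two such gates, a direction $A_0$ and a scale $s>0$, subject to (S1)–(S4) and (N) below. Put $D(t)=\{|a-a_0|\le t,\ |b-b_0|\le t\}$. The first four conditions are imposed at $A_0$. In them $C_1$ is a large constant depending only on Step 1, and $\sigma_{\min}$ is the smaller singular value.

**(S1)** $h_+=h_-=c$; $\ \det E=s^d$; $\ |E/s-I|\le\frac12$; $\ |K^\perp|,|L^\perp|\le1/s$; $\ \max(|k|/2,|l|)\le1$.

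**(S2)** $\Delta_l\le C_1\kappa/\varepsilon$; $\ \Delta_k\le2C_1\kappa/\varepsilon$; $\ \varepsilon/2\le\lambda\le1-\varepsilon/2$; $\ |K(X_--X_+)|\le2$.

**(S3)** $|\beta/\kappa-t\beta_*|\le R\gamma/\varepsilon$ for some $\beta_*\in S$ and $t_0\varepsilon\le|t|\le1$; $\ \operatorname{dist}(\alpha,\mathbb R\beta)\ge\rho\kappa$.

**(S4)** $|\xi|\le2/\varepsilon$; $\ \sigma_{\min}(\alpha+\xi\beta)\ge\rho\kappa$.

Since $\gamma\ll\varepsilon^2$, condition (S3) implies $\sigma_{\min}(\beta)\ge\varepsilon\kappa/C$ and $|\beta|\le C\kappa$.

The last condition links the state with the topology of $f$. Given $\theta$, call the horizontal edge $(i,j)$ of $\mathbb Z^2$ *marked* if $\theta\in B_++z(v)$ for some $v\in\Lambda$ with $K(v)=i$, $L(v)=j$. Call it *strictly marked* if this holds with $B_+^\circ$. For vertical edges use $B_-$ and $B_-^\circ$.

**(N)** For every $A\in D(2r)$ and every $\theta$, the plane $\Pi_\theta$ contains two families of points $P(i,j)$, $Q(i,j)$. In each family the coordinates $(K,L)$ differ from $(i,j)+\mathrm{const}$ by at most $1/10$ in each entry. Write $\sim$ for connection by a path in $\Pi_\theta$, inside $\{f>c\}$ for the $P$'s and inside $\{f<c\}$ for the $Q$'s. Then:

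| edge $(i,j)$ | if unmarked | if strictly marked |
|---|---|---|
| horizontal | $P(i,j)\sim P(i+1,j)$ | $Q(i,j-1)\sim Q(i,j)$ |
| vertical | $Q(i-1,j)\sim Q(i,j)$ | $P(i,j)\sim P(i,j+1)$ |

We record how the data vary on $D(2r)$. We have $dk=K^\perp dA$ and $dl=L^\perp dA$. The basis vectors defining $E$ have $y$-components on which $k,l$ are $O(1)$. So by (1), $E/s$ changes by $O(r)$, and $k,l$ change by combinations of $k,l$ with coefficients $O(r)$.

Now differentiate the equations $G_i=h$ using (1), and average over $i$. For any pair of gates this gives
$$d(h^1,h^2)=\alpha E\,da+\beta E\,db+O\big(\delta(1+\Delta)\big)\,s\,(|da|+|db|),\tag2$$
$$d\vartheta_\pm=-K(X_\pm)\,da-L(X_\pm)\,db+O(\delta+\Delta)(|da|+|db|).\tag3$$
In a state, therefore, $\alpha,\beta,\Delta_k,\Delta_l,\xi,\lambda$ and $K(X_--X_+)$ stay within $O_*(r)$ of their values at $A_0$.

**3. The first state and the set $\mathcal U$.** Take the frame $(y^1,y^2,p)$ and $s=1$. Choose $e\in U_1$ with all $e(u_i)$ distinct, and choose $e'\in U_2$. Put
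$$y_i^+=\kappa\,(e(u_i),e'(u_i)),\qquad y_i^-=(0,\tfrac12)-y_i^+,\qquad p_i^\pm=0.$$
Let $G^+$ have type 1 and $G^-$ type 2. Then $\alpha=\kappa T(e)$, $\beta=\kappa T(e')$, $\xi=0$ and $\lambda=\frac12+O(\kappa)$. So (S1)–(S4) hold, apart from the equations $h_\pm=c$.

In the square lattice, replace each horizontal edge by $d+1$ parallel edges and each vertical edge by $d+1$ edges in series. Draw this graph and its dual periodically. Let $P(i,j)$ be the original vertices. Let $Q(i,j)$ be the dual vertex in the original square with lower left corner $(i,j)$.

Apply a $\mathbb Z^2$-equivariant diffeomorphism so that the crossings with the dual graph are the points $y_i^+$ on the horizontal edge $(0,0)$ and $y_i^-$ on the vertical edge $(0,0)$.

Choose a smooth periodic function $F(y)$ equal to $t_1^2-t_2^2$ near each crossing, in local coordinates whose axes are the edge and its dual. Let $F$ be positive on the rest of the graph and negative on the rest of the dual graph. Put
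$$f_0=\Theta F(y)+\sum_{i,\pm}\chi_i^\pm(y)\,\Gamma_i^\pm(p),\qquad
\Gamma_i^\pm(p)=\frac{\nu_i^\pm(\sin2\pi p)}{2\pi}\pm\sum_j\sin^2\pi p^j .$$
Here $\nu^+=\nu^1$, $\nu^-=\nu^2$, and the sine is taken coordinatewise. The $\chi_i^\pm$ are periodic bump functions with disjoint supports, equal to 1 near $y_i^\pm$.

Let $\Theta$ be large, $f$ be $C^2$-close to $f_0$, and $|A|,|c|\le1$. On each plane, $f$ has a nondegenerate saddle near each crossing. If its value exceeds $c$, the ends of the edge are connected in $\{f>c\}$. If its value is below $c$, the ends of the dual edge are connected in $\{f<c\}$.

The saddle value near $y_i^\pm$ is a periodic function of $\theta+Ay_i^\pm$, also depending on $A$. It is as $C^1$-close to $\Gamma_i^\pm$ as we wish. Restrict these functions to a small ball about $0$, and extend them to $\mathbb R^d$ by a cut-off interpolating with their linear parts. This gives the functions $g_i^\tau$ of Step 2.

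Off $\mathbb Z^d$ we have $\langle\Gamma_i^+\rangle>0>\langle\Gamma_i^-\rangle$. Hence, for small $A$ and $c$, the saddles of a horizontal edge can all be $\le c$ only when $\theta$ lies in a translate of that small ball. The same holds for the saddles of a vertical edge being all $\ge c$. This gives (N) for all small $A$.

Finally, $\beta$ has rank 2. So by (2) we can solve $h_+=h_-=c$ with $A_0$ as small as needed. Thus every $(f,c)$ in a neighbourhood $\mathcal U$ of $(f_0,0)$ has a state. Neither $\mathcal U$ nor $r$ depends on $\eta$.

The inductive step is the following lemma, proved in Steps 4 and 5.

**Lemma 2.** *There is a number $\mathcal N\ge\eta^{2-d(d+2)}/C_r$ such that every state has $\mathcal N$ successors. These are states, denoted by primes, with the following properties.*

*(a) The domains $D'(2r)$ are disjoint and lie in $D(r)\cap\{|h_\pm-c|\le C\eta s\}$. In the coordinates $(a,b)$, each has diameter $O(\eta)$ and volume at least $\eta^{d(d+2)}/C_r$.*

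*(b) We have $\eta s/2\le s'\le2\eta s$. On $D'(2r)$,*
$$k'=l,\qquad l'=xk+wl,\qquad \eta^d/3\le x\le3\eta^d,\qquad \varepsilon/2\le|w|\le1-\varepsilon,$$
*and $|da'|+|db'|\le C\eta^{-d-1}(|da|+|db|)$.*

*(c) For $A\in D'(2r)$, the points of the old state satisfy $P(1,0)\sim P(0,0)\sim P(0,1)$ in some plane, and $Q(-1,0)\sim Q(0,0)\sim Q(0,-1)$ in some plane.*

**4. Resonances.** Fix a state. With $t$ as in (S3), put $\kappa'=\kappa$ if $|t|\le t_0$, and $\kappa'=\gamma\kappa$ otherwise.

*Choice of a ball.* There is an index $j$ such that $\operatorname{dist}(S_j,\mathbb R\beta)\ge1/C$ and every $e\in U_j$ admits a unit vector $(a^\circ,b^\circ)$ with
$$\alpha a^\circ+\beta b^\circ=0,\qquad e(a^\circ)=0,\qquad e(b^\circ)\ge q.\tag4$$
Here $\alpha,\beta$ are taken at $A_0$, and $q>0$ depends only on $\varepsilon,\gamma,\rho$.

Indeed, the first requirement excludes at most one index. The best $q$ for a given $e$ is the distance from $(0,e)$ to the three-dimensional span of $(e,0)$ and the rows of $(\alpha,\beta)$. It vanishes only if $e=\upsilon\beta$ for a row $\upsilon\in\mathbb R^2$ with $\upsilon\alpha\wedge\upsilon\beta=0$. This quadratic condition is nontrivial, since $\beta$ has rank 2 and $\alpha\notin\mathbb R\beta$. So it excludes at most two lines of covectors $e$, and hence at most two balls.

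Thus, among any three balls, one has a positive $q$. The pairs $(\alpha/\kappa,\beta/\kappa)$ lie in a compact set where these conditions hold, so $q$ is uniform. Fix such an index $j$.

*The surface $\Sigma$.* Let $\mu_\pm$ be the number $\mu^\tau$ for the type of $G^\pm$. Consider
$$\Sigma=\{h_+=c-\eta s\mu_+,\quad h_-=c+\eta s\mu_-\}.$$
Let $\hat b\in\mathbb R^{d-2}$ be obtained from $b$ by omitting two coordinates which carry a largest minor of $\beta E$ at $A_0$. By (2), a part of $\Sigma\cap D(r/2)$ is a graph over a cube $\mathcal Q$ of side $r/C_*$ in the coordinates $(a,\hat b)$.

*The lattice condition.* Put $\hat E_0=E(A_0)/s$. Up to a linear distortion $I+O(r)$, the map $(\eta^dK,\ z/\eta s)$ takes $\Lambda\cap\ker L$ to the unimodular lattice
$$\Lambda_a=\{(\eta^di,\ \eta^{-1}\hat E_0(p-ai)):\ i\in\mathbb Z,\ p\in\mathbb Z^d\}.$$
Let $\mathcal T$ be the set of lattices $g\mathbb Z^{d+1}$ for which $g\in SL_{d+1}(\mathbb R)$, $|g-I|<\delta_2$, and the first row of $g^{-1}$ has the form $(\ast,\kappa'e)$, with $e$ in the open ball concentric with $U_j$ of half its radius. The last $d$ entries of this row belong to a smooth coordinate system near $I$. So $\mathcal T$ is open and has Haar measure at least $p_*\kappa'^d$, where $p_*>0$ depends only on $\delta_2$ and Step 1.

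We use the equidistribution of expanding horospheres, in the form dual to [10, Theorems 4 and 5]:

> For a cube in $\mathbb R^d$ and an open set $\mathcal T$ of unimodular lattices in $\mathbb R^{d+1}$, consider the proportion of $a$ in the cube with $\{(\eta^di,\eta^{-1}(p-ai))\}\in\mathcal T$. Its lower limit as $\eta\to0$ is at least the normalized Haar measure of $\mathcal T$.

Our cubes have a fixed size, their centres modulo $\mathbb Z^d$ and the matrices $\hat E_0$ lie in compact sets, and there are only eight sets $\mathcal T$. Hence, for small $\eta$ and uniformly in the state, $\Lambda_a\in\mathcal T$ on a proportion at least $p_*\kappa'^d/2$ of $\mathcal Q$.

At such a point the first row of $g^{-1}$ defines a primitive integer covector $N$ on $\Lambda\cap\ker L$. Extend it to $\Lambda$, which can be done uniquely up to adding multiples of $L$. Write
$$N=n\cdot\zeta+N_1K+N_2L=xK+wL+\tilde N(z),$$
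so that
$$x=n\cdot a+N_1,\qquad w=n\cdot b+N_2,\qquad\tilde N=nE^{-1}.$$
Then $x=(1+O(\delta_2))\eta^d$ and $n\in\kappa'\eta^{-1}U_j\hat E_0$. Write
$$n\cdot(\vartheta_--\vartheta_+)=\tilde N(\theta_--\theta_+)=j_0+\psi,\qquad j_0\in\mathbb Z,\quad0\le\psi<1 .$$

*The phase condition.* Call the point **good** if, in addition, each of $w$, $\psi$, $w+\psi$ is at distance at least $\varepsilon$ from $\mathbb Z$. We claim that good points fill a proportion at least $p_*\kappa'^d/4$ of $\mathcal Q$.

There are at most $C(\kappa'/\eta)^d$ possible vectors $n$. Fix one, $n=\kappa'\eta^{-1}e\hat E_0$. Using (4), put $(da,db)=(\hat E_0^{-1}a^\circ,\hat E_0^{-1}b^\circ)$, and foliate $\mathcal Q$ by lines of direction $(da,d\hat b)$. Along these lines $n\cdot a$ is constant. By (2), their lifts to $\Sigma$ have tangent vectors within $O_*(\delta+r)$ of $(da,db)$.

By (3), the three phases have derivatives
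$$n\cdot db,\qquad-\lambda\,n\cdot db,\qquad(1-\lambda)\,n\cdot db,$$
with errors $\big(O(\kappa/\varepsilon)+O_*(\delta+r)\big)|n|$. Now $n\cdot db\ge q|n|/C$, both $\lambda$ and $1-\lambda$ exceed $\varepsilon/3$, and $\kappa\ll\varepsilon^2q$. So each derivative has constant sign, varies by at most a factor 2, and has size at least $1/(C_*\eta)$.

On each line the phase condition therefore fails on a set of length at most $C\varepsilon\cdot\operatorname{side}(\mathcal Q)+O_*(\eta)$. Only lines with $\operatorname{dist}(n\cdot a,\mathbb Z)\le2\eta^d$ matter. Their transverse measure is at most $C\eta^d\operatorname{side}(\mathcal Q)^{2d-3}$. Summing over $n$, we lose a proportion at most $C\kappa'^d(\varepsilon+C_r\eta)$ of $\mathcal Q$. Since $\varepsilon\ll p_*$, the claim follows.

At a good point choose $N_2$ so that
$$\psi,\ \psi+w\in[\varepsilon,1-\varepsilon].\qquad\text{Then }\ \varepsilon\le|w|\le1-2\varepsilon.\tag5$$

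**5. The successor of a good point.** Take a new frame with $K'=L$ and $L'=N$. As the basis of $\Lambda\cap\ker L\cap\ker N$ use the vectors corresponding to the last $d$ columns of $g$. Then $E'=\eta s(I+O(\delta_2))$.

Choose $v_*\in\Lambda$ with $L(v_*)=0$ and $N(v_*)=1$. Let $v_i\in\Lambda\cap\ker L\cap\ker N$ be defined by $z(v_i)=-E'u_i$. Define the new gates by
$$G_i'^{+}=G_i^-\text{ translated by }v_i-j_0v_*,\qquad G_i'^{-}=G_i^+\text{ translated by }v_*-v_i .$$
Put $e=\eta s\tilde N/\kappa'$ and $\sigma=\pm T(eE'/\eta s)$, with the plus sign if $G^-$ has type 1.

*The new direction $A_0'$.* Averaging the equations for the new centres gives
$$h'_+=h_-+\langle\nu_i(E'u_i)\rangle+O(\delta\eta s),\qquad h'_-=h_+-\langle\nu_i(E'u_i)\rangle+O(\delta\eta s),$$
with $\nu$ of the appropriate type in each formula. By the definition of $\Sigma$, at the good point $h'_\pm-c=O(\delta_2\eta s)$.

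Now keep $b$ fixed and vary $a$. The integers $K(v_i)=-\tilde N(z(v_i))/x$ do not change, and they differ by $O(\eta)$ from the values of $k$ on the $y$-components of the $v_i$. Apply (2) to the new gates in the old frame. The derivative of the pair of new heights with respect to $a$ is
$$\frac{\kappa'}{x}\big(\sigma+O_*(\delta+r+\eta)\big)E,$$
where $x$, $\sigma$, $E$ are frozen at the good point. Since $\sigma\in S$, we can solve $h'_+=h'_-=c$ by moving $a$ a distance at most $C\delta_2\eta^{d+1}/\kappa'$. Call the resulting direction $A_0'$.

The move changes $x/\eta^d$ and $E'/\eta s$ by $O(\delta_2)$. It changes $e$ and $\psi$ by $O_*(\eta)$ and leaves $w$ fixed. So at $A_0'$ we have $|E'/\eta s-I|\le\delta_1/2$, $e\in U_j$ and $\sigma\in\pm S_j$. Put $s'=(\det E')^{1/d}$.

*Conditions (S1)–(S4).* We have $k'=l$ and $l'=xk+wl$. Also
$$|N^\perp|=|\tilde N+xK^\perp+wL^\perp|\le C\kappa/\eta s .$$
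These give (S1).

On the $y$-component of $v_i$, the form $k'$ equals $-L^\perp(z(v_i))=O(\eta)$. The form $l'$ equals $-N^\perp(z(v_i))=\tilde N(E'u_i)+O(\eta)$. Hence, at $A_0'$,
$$\alpha'=\beta+O(\eta),\qquad\beta'=w\beta+\kappa'\sigma+O_*(\eta),\tag6$$
$$\Delta'_k\le\Delta_l+O(\eta),\qquad\Delta'_l\le(1-2\varepsilon)\Delta_l+C\kappa+O_*(\eta).$$
This gives the first two bounds in (S2), if $C_1$ is large.

Up to vectors $(0,O(\eta s))$ we have $X'_+=X_--j_0v_*+v_0$ and $X'_-=X_++v_*-v_0$. Moreover, $N(X_--X_+)=w\lambda+j_0+\psi+O(\eta^d)$. Therefore $K'(X'_--X'_+)=-\lambda+O(\eta)$ and
$$\lambda'=1-\big((1-\lambda)\psi+\lambda(\psi+w)\big)+O(\kappa).$$
By (5), the rest of (S2) follows.

For (S3) there are two cases.

- If $|t|\le t_0$, then $\kappa'=\kappa$. By (6), $\beta'/\kappa$ is within $\omega$ of $\sigma$ and so belongs to $S$. Take $t'=1$.
- If $|t|>t_0$, take $t'=wt$ and keep $\beta_*$. The new error is at most $(1-2\varepsilon)R\gamma/\varepsilon+R\gamma+O_*(r)\le R\gamma/\varepsilon$.

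In both cases, (6) and $\operatorname{dist}(S_j,\mathbb R\beta)\ge1/C$ give $|\alpha'\wedge\beta'|\ge\kappa'|\beta|/C$. Thus $\operatorname{dist}(\alpha',\mathbb R\beta')\ge\gamma\varepsilon\kappa/C\ge\rho\kappa$.

Finally, $\xi'=-1/(w-x\xi)$. So (6) gives $\alpha'+\xi'\beta'=-\kappa'\sigma/w+O_*(\eta)$, which proves (S4).

*The new domain.* Comparing (1) in the two frames gives
$$E\,da=xE'\,db',\qquad E\,db=E'(da'+w\,db').$$
By continuation from $A_0'$, on $D'(2r)$ the coordinate $a$ varies by $O(r\eta^{d+1})$ and $b$ by $O(r\eta)$. The quantities $x/\eta^d$, $E'/\eta s$, $w$, $\psi$, $h_\pm/\eta s$ and $h'_\pm/\eta s$ vary by $O(r)$. The Jacobian of $(a',b')\mapsto(a,b)$ is comparable to $\eta^{d(d+2)}$. This proves (b), and all of (a) except disjointness.

*Condition (N).* Let $A\in D'(2r)$. Then $\psi,\psi+w\in[\varepsilon/2,1-\varepsilon/2]$. The sets $B_\pm$ have diameter $O(\eta s)$, and $\theta_\pm\in B_\pm^\circ$. Put
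$$\Phi(i,j)=xi+wj+\tilde N(\theta-\theta_+).$$
If $v$ marks the old edge $(i,j)$, then
$$\Phi(i,j)=\begin{cases}N(v)+O(\kappa)&\text{for a horizontal edge,}\\ N(v)+j_0+\psi+O(\kappa)&\text{for a vertical edge.}\end{cases}\tag7$$
In particular, the horizontal and vertical edges $(0,0)$ are never both marked. Taking $\theta=\theta_-$ and $\theta=\theta_+$ proves (c).

Let $P'(j,j')$ be a point $P(i,j)$ with $|\Phi(i,j)-j'-\frac12|\le x$. Let $Q'(j,j')$ be a point $Q(i,j)$ with $|\Phi(i,j)-\psi-j'-\frac12|\le x$. In each family the error in $K'$ is at most $1/10$. The error in $L'$ is at most $x+(x+|w|)/10\le1/10$.

Put $I_{j'}=[j'+\varepsilon/4,\ j'+1-\varepsilon/4]$. By (7),
$$P(i,j)\sim P'(j,j')\ \text{ if }\Phi(i,j)\in I_{j'},\qquad Q(i,j)\sim Q'(j,j')\ \text{ if }\Phi(i,j)-\psi\in I_{j'} .$$
Lemma 1 applies to both old gates, with the matrix $E'$ and $\ell=\eta s$.

For the new horizontal edge $(j,j')$, consider the vectors $v$ with $L(v)=j$ and $N(v)=j'-j_0$, and use Lemma 1(a).

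- If the new edge is unmarked, one of these vectors strictly marks an old vertical edge $(i,j)$. Then $\Phi(i,j)=j'+\psi+O(\kappa)$ and $\Phi(i,j+1)=j'+\psi+w+O(\kappa)$ both lie in $I_{j'}$. So $P'(j,j')\sim P'(j+1,j')$.
- If it is strictly marked, none of these vectors marks an old vertical edge. By (7), $Q'(j,j'-1)\sim Q'(j,j')$.

For the new vertical edge $(j,j')$, consider the vectors $v$ with $L(v)=j$ and $N(v)=j'+1$, and use Lemma 1(b).

- If the new edge is unmarked, one of these vectors strictly marks an old horizontal edge $(i,j)$. Then $\Phi(i,j)-\psi$ and $\Phi(i,j-1)-\psi$ both lie in $I_{j'}$. So $Q'(j-1,j')\sim Q'(j,j')$.
- If it is strictly marked, none of these vectors marks an old horizontal edge. By (7), $P'(j,j')\sim P'(j,j'+1)$.

This is (N) for the successor.

*The count.* The good points have measure at least $1/C_r$ in $\mathcal Q$. Choose a maximal family of them that is $C_*$-separated in the norm $\max(|a|/\eta^{d+1},\,|\hat b|/\eta)$. If $C_*$ is large, their successors have disjoint domains $D'(2r)$. The family has at least
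$$\eta^{-d(d+1)-(d-2)}/C_r=\eta^{2-d(d+2)}/C_r$$
members. Keeping the same number for every state proves Lemma 2. ∎

**6. Proof of Theorem 2.** Iterate Lemma 2 from the first state. The domains $D(r)$ define a Cantor set of directions. Give it the probability measure that assigns mass $\mathcal N^{-J}$ to each domain of generation $J$. We estimate the mass of a Euclidean ball of small radius $\varrho$ in the space of matrices $A$. The domains are very elongated, so two ranges of generations enter.

First, suppose $\varrho\le(\eta^{d+1}/C_r)^J$. By Lemma 2(b), a ball which meets a domain $D(r)$ of generation $J$ lies in the corresponding $D(2r)$. So it meets at most one such domain.

Second, consider a state of generation $J$. With $k,l,\xi$ frozen at $A_0$, write
$$A-A_0=s\big(t_1(k+\xi l)+t_2\,l\big),\qquad t_1,t_2\in\mathbb R^d .$$
The form $k+\xi l$ vanishes on $y_*=(0,1)$. Hence $(A-A_0)y_*=s\,l(y_*)\,t_2$. Since $l'(y_*)=(w-x\xi)\,l(y_*)$, induction gives $s|l(y_*)|\ge(\eta/C_*)^J$.

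So if $\varrho\le(\eta/C_r)^{J+1}$, all successors meeting our ball have $t_2$ in one ball of radius $C_*\eta$. They also satisfy $|h_\pm-c|\le C\eta s$.

By (1), (2) and (S4), the derivative of the map
$$(a,b)\mapsto(t_2,\ h^1/s,\ h^2/s)$$
on $D(2r)$ is within $O_*(\delta+r)$ of a constant surjective matrix whose right inverse has norm $O_*(1)$. Indeed, at fixed $t_2$ the $t_1$-derivative of the last two components is $\alpha+\xi\beta+O_*(\delta+r)$. These successors therefore lie in a set of volume at most $C_*\eta^{d+2}$. By Lemma 2(a), their number is at most
$$C_r\,\eta^{d+2-d(d+2)}\le C_r\,\eta^d\,\mathcal N .$$

Let $J_1$ and $J_2$ be the largest integers with $(\eta^{d+1}/C_r)^{J_1}\ge\varrho$ and $(\eta/C_r)^{J_2}\ge\varrho$. The two estimates bound the mass of the ball by
$$\mathcal N^{-J_1}(C_r\eta^d)^{J_2-J_1}.$$
This is at most a constant, depending on $\eta$, times $\varrho^{\,d_\eta}$, where
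$$\lim_{\eta\to0}d_\eta=\frac{d(d+2)-2}{d+1}+d\Big(1-\frac1{d+1}\Big)=2d-\frac2{d+1}.$$
By the mass distribution principle, every set of positive measure has dimension at least $d_\eta$.

For small $\eta$ we have $d_\eta>2d-1$, so the measure vanishes on proper algebraic subsets. Property (i) fails only on a countable union of these. Hence it holds almost everywhere.

Now fix any direction in the Cantor set. By Lemma 2(b), the quantity $\max(|k|/2,|l|)$ decreases by a factor at most $1-\varepsilon/2$ in each generation. Thus $k,l\to0$.

Write a linear form $\varphi$ of norm one on $\mathbb R^2$ as $\varphi_1k+\varphi_2l$. Then $\max(|\varphi_1|,|\varphi_2|)\to\infty$, uniformly in $\varphi$. On each of the two triples of points in Lemma 2(c), the form $\varphi$ oscillates by at least $\frac35\max(|\varphi_1|,|\varphi_2|)$. This is (ii). Letting $\eta\to0$ completes the proof. ∎

**7. Proof of Theorem 1.** We show that (i) and (ii) imply that $\Pi$ is chaotic.

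By (i), every plane parallel to $\Pi$ is dense in $T^m$. So a path in $\{f>c\}$ or $\{f<c\}$ has translates with the same property in every such plane.

Take paths of both signs, of diameter at least $W$, in one plane. The level $\{f=c\}$ separates them. By unicoherence of the plane, so does one of its components. If this component is bounded, one of the paths lies in a bounded complementary domain. In either case the component has diameter at least $W$.

Let $W\to\infty$, choose a base point on each component, and pass to a convergent subsequence of base points in $T^m$. Taking Hausdorff limits of subcontinua in discs of each fixed radius, we obtain an open line in the limiting plane.

Next let $\varphi$ be a nonzero linear form on $\Pi$. By (i), the integer covectors vanishing on $\ker\varphi$ form a group of rank at most one. So each half-line parallel to $\ker\varphi$ is dense in a coset of a subtorus of codimension at most one. Consequently there is $W_0$ such that every half-strip parallel to $\ker\varphi$, of $\varphi$-width $W_0$, is dense in $T^m$.

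Consider a strip of $\varphi$-width $W$ in any of our planes. By (ii), there is a path in $\{f\ne c\}$ along which $\varphi$ increases by more than $W+W_0$. It stays in $\{f\neq c\}$ under all small translations in $T^m$. By density, we can place its initial point in the adjacent strip of width $W_0$ on the side of smaller $\varphi$, arbitrarily far along in either direction.

These translates cross the given strip. Hence every connected subset of $\{f=c\}$ inside the strip is bounded. ∎

**Remarks:** 1. The codimension statement cannot hold for all generic pairs $(f,c)$: a level close to the maximum of a Morse function has no open lines. We have proved it on an open set. We have not proved that it holds for every generic pair that has a chaotic direction. The full-measure part of Novikov's conjecture is not addressed here, and we do not claim that the exponent is sharp.

2. The hypothesis $m\ge4$ enters through the rank of the $2\times d$ matrices $T(e)$. The two kinds of bands must be brought to the point of breaking at the same level $c$. These are two equations, and for $d\ge2$ the two different simplices make them independent.

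3. Our open lines leave every strip, so the conclusion of Theorem 1 of [1] fails for them. This does not exclude an asymptotic direction in the weak sense, as happens for three periods in [12].
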